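# Hives are action variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct action variables on every symplectic quotient of a product of coadjoint orbits of $U(n)$, with the Knutson–Tao hive polytope as momentum polytope. They are growth rates of the monodromy of a Fuchsian system. They give a continuous measure-preserving map from Hermitian matrices with sum zero to hives, and a homeomorphism from the space of spectral curves onto the hive cone. The same method shows that, on a compact Riemann surface and in every rank, WKB growth rates exist for almost every spectral curve and are rational combinations of its real periods.

## 1. Introduction

Fix $n\ge1$ and $m\ge3$. Let $\mathcal A$ be the space of $m$-tuples $A=(A_1,\dots,A_m)$ of Hermitian $n\times n$ matrices with sum zero. For a list $\lambda=(\lambda_1,\dots,\lambda_m)$ of weakly decreasing spectra, put
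$$M_\lambda=\{A\in\mathcal A:\operatorname{spec}A_a=\lambda_a\}/U(n).$$
This is a symplectic quotient of a product of flag manifolds. Hamilton's equations are $\dot A_a=i[\nabla_a\mathcal H,A_a]$.

Flaschka and Millson [FM] found action variables on $M_\lambda$ when the flag manifolds are projective spaces, extending the bending flows of Kapovich–Millson and Klyachko for $n=2$. They asked for an explicit family of Hamiltonians with periodic flows for arbitrary flag manifolds, with a momentum polytope whose lattice points count tensor product multiplicities. We solve this problem for $U(n)$.

### Previous results

- Knutson and Tao [KT1, KT2] showed that integral hives count the multiplicities, so hive polytopes and symplectic quotients have matching volumes. Coquereaux and Zuber [CZ, §3.3] record the construction of a measure-preserving map as an open problem.
- Toric degenerations give integrable systems with polyhedral images on large classes of spaces (Harada–Kaveh [HK], Hoffman–Lane [HL]). These are defined by the gradient-Hamiltonian flow of a chosen degeneration. For three generic orbits, a preprint of Weitsman [W] proposes a torus action with a different polytope. The spectral curves for $n=m=3$ are studied in [HJRSW].
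- Speyer [Sp] and Alekseev–Podkopaeva–Szenes [APS] obtained the hive cone as a tropical limit of the multiplicative Horn problem.
- Gaiotto, Moore and Neitzke [GMN] predicted that growth rates of monodromy are periods of the spectral curve. In rank two this is classical WKB theory. In higher rank, Katzarkov, Noll, Pandit and Simpson [KNPS] proved it along noncritical paths and constructed global limits depending on an ultrafilter.
- For Stokes matrices, Alekseev, Neitzke, Xu and Zhou [ANXZ] conjectured that such growth rates are periods satisfying rhombus inequalities, and proved it in a degenerate limit. Theorem 1 includes a Fuchsian counterpart for the leading exponents.

### Statements

Fix a triangulation $\mathcal T$ of a polygon with vertices $0,\dots,m-1$, read mod $m$. Let $\Delta$ be the set of $\mathbf p\in\mathbb Z_{\ge0}^m$ with $|\mathbf p|=n$ that are supported on a triangle of $\mathcal T$. Write $\mathbf a$ for the unit vector of the vertex $a$, and $\mathbf o$ for $n$ times the unit vector of the vertex $0$. Then $|\Delta|=N+1$, where
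$$N=n+(m-2)n(n+1)/2.$$
A *hive* is an $x\in\mathbb R^\Delta$ with $x_{\mathbf o}=0$ and
$$x_{\mathbf q+\mathbf a+\mathbf b}+x_{\mathbf q+\mathbf a+\mathbf c}\ \ge\ x_{\mathbf q+2\mathbf a}+x_{\mathbf q+\mathbf b+\mathbf c}$$
for every ordering $a,b,c$ of a triangle and every $\mathbf q\ge0$ supported on it with $|\mathbf q|=n-2$. The hive has *boundary* $\lambda$ if its increments along the side from $a-1$ to $a$ are $\lambda_{a,1},\dots,\lambda_{a,n}$.

Let $P_\lambda$ be the polytope of hives with boundary $\lambda$. Normalize Lebesgue measure on it by the lattice of integer vectors parallel to it. For integral $\lambda$, it has $\dim(V_{\lambda_1}\otimes\dots\otimes V_{\lambda_m})^{U(n)}$ lattice points [KT1].

Fix real numbers $z_1<\dots<z_m$ and put $L(z)=\sum_a A_a/(z-z_a)$. The *spectral curve* $\det(w-L(z))=0$ is encoded by the characteristic polynomial $\chi(A)$ of $\prod_a(z-z_a)\,L(z)$. This is a matrix polynomial of degree at most $m-2$, so $\chi$ takes values in an affine space $B$ of dimension $N$. The components of $\chi$ are the Gaudin, or Hitchin, Hamiltonians.

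The poles cut $\mathbb R\cup\infty$ into the intervals $I_a=(z_a,z_{a+1})$ and $I_0\ni\infty$. On the closed upper half-plane minus the poles, solve
$$\Psi'=\frac{it}{2\pi}\,\Psi L,\qquad\Psi(\infty)=1. \tag{1}$$
Then $\Psi\Psi^*$ is a constant positive definite matrix $H_a$ on $I_a$ (compare [AM]). Define
$$\det\Big(\sum_a y_aH_a\Big)=\sum_{\mathbf p}F_{\mathbf p}\,y^{\mathbf p},\qquad h^t(A)=\Big(\frac1t\log F_{\mathbf p}\Big)_{\mathbf p\in\Delta}.$$

Let $S$ be the part of the normalized reduced spectral curve lying over the closed upper half-plane, including $\infty$. Put
$$d\phi=-\tfrac1\pi\operatorname{Im}(w\,dz).$$
A *period* is an integral of $d\phi$ over an integer 1-chain in $S$ that avoids the poles and has boundary over $\bigcup I_a$.

**Theorem 1.**

(a) As $t\to\infty$, $h^t$ converges almost everywhere to a continuous map $h$ from $\mathcal A$ to the hive cone. The boundary of $h(A)$ is the list of spectra of $A$.

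(b) We have $h=\bar h\circ\chi$, where $\bar h$ is a homeomorphism from $\chi(\mathcal A)$ onto the hive cone.

(c) For every $\lambda$ with $M_\lambda\neq\emptyset$, $h$ maps $M_\lambda$ onto $P_\lambda$. It pushes Liouville measure to $(2\pi)^r$ times Lebesgue measure, where $r=\dim P_\lambda$.

(d) For every such $\lambda$, there is a dense open subset of $P_\lambda$, with dense preimage, over which $h$ is the momentum map of a free action of an $r$-torus whose orbits are the fibres. There each $h_{\mathbf p}$ is smooth, has a $2\pi$-periodic flow, and is locally a period plus a constant.

(e) Flipping a diagonal of $\mathcal T$ changes $h$ by the tropical octahedron recurrence.

For $m=3$, the Helton–Vinnikov theorem identifies $\chi(\mathcal A)$ with the plane curves of degree $n$ that are hyperbolic with respect to a fixed point. So (b) parametrizes these curves, singular ones included, by hives.

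For the second theorem, let $C$ be a compact Riemann surface of genus $g\ge2$. Let $\mathcal M_B$ be its $GL_n(\mathbb C)$ character variety, $\mathcal M_{\rm Hod}$ the moduli space of $\hbar$-connections of rank $n$ and degree $0$, and $\vartheta$ the tautological form on $T^*C$.

**Theorem 2.** Let $\Sigma\subset T^*C$ be a smooth spectral curve such that $\gamma\mapsto\operatorname{Re}\int_\gamma\vartheta$ is injective on $H_1(\Sigma,\mathbb Z)$. Almost every spectral curve has this property. For each nonzero regular function $F$ on $\mathcal M_B$ there is $\gamma_F\in H_1(\Sigma,\mathbb Q)$ such that
$$\hbar\log|F(\text{monodromy})|\longrightarrow\operatorname{Re}\int_{\gamma_F}\vartheta$$
whenever $\hbar$-connections with $\hbar>0$ converge to a Higgs bundle with spectral curve $\Sigma$.

This applies, for example, to the trace of the holonomy of $\nabla+\hbar^{-1}\Phi$ along any loop. The limit needs no subsequence and depends only on $\Sigma$ and the loop.

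We do not treat other compact groups or identify the cycles combinatorially. In Theorem 2 we prove that $\gamma_F$ is rational, whereas [GMN] predict that it is integral.

**Method.** A subsequential limit of (1) is a family of lattices over a valued field. We show that it can be triangulated by flat triangles, however singular the spectral curve is. Summing a $K_2$-type cocycle over the triangles confines the limit to a countable set. Since the relevant sets of limits are connected, they are points.

## 2. Limits of flat connections

All valuations are real and written $v=\log|\cdot|$. Put $\mathcal O=\{v\le0\}$ and $\mathfrak m=\{v<0\}$.

Fix $t_k\to\infty$ and a nonprincipal ultrafilter $\omega$. On complex sequences with $|c_k|\le e^{O(t_k)}$, put $v(c)=\lim_\omega\frac2{t_k}\log|c_k|$. The quotient by $\{v=-\infty\}$ is an algebraically closed valued field $\mathbb K\supset\mathbb C$, and $v$ is trivial on $\mathbb C$. Let $\varpi^s=(e^{st_k/2})$, so that $v(\varpi^s)=s$.

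A *lattice* is the $\mathcal O$-span of a basis of $\mathbb K^n$. Any two lattices $\Lambda,\Lambda'$ have bases $e_i$ and $\varpi^{a_i}e_i$ with $a_1\ge\dots\ge a_n$. Write $\vec d(\Lambda,\Lambda')=(a_i)$.

Lemmas 3 and 4 are essentially in [KNPS]. We include proofs because we need to allow ties.

**Lemma 3.** Suppose $\vec d(\Lambda,\Lambda')=a$, $\vec d(\Lambda',\Lambda'')=b$ and $\vec d(\Lambda,\Lambda'')=a+b$. If $e_i$ and $\varpi^{a_i+b_i}e_i$ are bases of $\Lambda$ and $\Lambda''$, then $\varpi^{a_i}e_i$ is a basis of $\Lambda'$.

*Proof.* Let $\nu,\nu',\nu''$ be the logarithmic norms that the lattices induce on $\bigwedge^j\mathbb K^n$. Then $\nu-\nu'\le a_1+\dots+a_j$ and $\nu'-\nu''\le b_1+\dots+b_j$. Both must be equalities on $e_1\wedge\dots\wedge e_j$.

Intersect $\Lambda$ and $\Lambda'$ with the span of $e_1,\dots,e_j$, and let $c_1\ge\dots\ge c_j$ be the relative position of the intersections. Then $\sum_{i\le j}c_i=\sum_{i\le j}a_i$ and $\sum_{i<j}c_i\le\sum_{i<j}a_i$. So $c_j\ge a_j$, and $\varpi^{a_j}e_j\in\Lambda'$. Comparing determinants finishes the proof. ∎

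In the rest of this section, $L$ is any continuous matrix function on a plane domain with holomorphic characteristic polynomial. Let $\Psi_k$ be invertible matrix functions with
$$t_k^{-1}\Psi_k^{-1}d\Psi_k\to\tfrac i{2\pi}L\,dz$$
locally uniformly along $\omega$. Assume that they define an element $\Psi(z)\in GL_n(\mathbb K)$ at one point, hence at all points. Put $\Lambda_z=\Psi(z)\mathcal O^n$. Then $\vec d(\Lambda_z,\Lambda_{z'})$ is the limit of $2/t_k$ times the logarithms of the singular values of $\Psi_k(z)^{-1}\Psi_k(z')$. By Gronwall's inequality, $z\mapsto\Lambda_z$ is locally Lipschitz.

A point is *ordinary* if near it the eigenvalues $w_1,\dots,w_n$ of $L$ are holomorphic, and any two are identical or nowhere equal. The other points form a discrete set and are called *special*. Let $\phi_i$ be a primitive of $-\frac1\pi\operatorname{Im}(w_i\,dz)$.

A piecewise $C^1$ path of ordinary points is *monotone* if the derivative of each $\phi_i-\phi_j$ along it is always positive, always negative, or always zero. A set of points to which the $\phi_i$ have been continued is *flat* if there is a basis $e_i$ with
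$$\Lambda_z=\bigoplus_i\mathcal O\,\varpi^{\phi_i(z)}e_i\quad\text{for all $z$ in the set.}$$

**Lemma 4.** If a monotone path joins $z$ to $z'$, then $\vec d(\Lambda_z,\Lambda_{z'})$ consists of the increments of the $\phi_i$. Every ordinary point has a flat neighbourhood.

*Proof.* Order the indices so that $\dot\phi_1\ge\dots\ge\dot\phi_n$. On $\bigwedge^j\mathbb C^n$ the equation along the path has coefficient $t(Y(s)+o(1))$. An eigenvalue $\mu(s)$ of $Y(s)$ with largest real part satisfies $2\operatorname{Re}\mu=\dot\phi_1+\dots+\dot\phi_j$.

Given $\epsilon>0$, fix a large $T$ and cut the path into pieces of length $T/t$. The transport along a piece is $e^{TY(s)}+o(1)$, and has norm at most $e^{T(\operatorname{Re}\mu+\epsilon)}$. So the sum of the first $j$ entries of $\vec d$ is at most the increment of $\phi_1+\dots+\phi_j$. This upper bound by eigenvalues holds along any path.

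Suppose $\dot\phi_j>\dot\phi_{j+1}$ or $j=n$. Then $\mu$ is simple and dominant, so $e^{TY}=e^{T\mu}(\Pi+O(\epsilon))$ with $\Pi(s)$ a continuous projection of rank one. Each piece preserves a narrow cone about the image of $\Pi$, and expands it by $|e^{T\mu}|(1+O(\epsilon))$. So the upper bound is attained. Between two such values of $j$, the bound is linear in $j$ while the sum is concave. Hence equality holds for all $j$.

At an ordinary point $q$, choose a direction on which distinct $d\phi_i$ take distinct values. Choose $q_\pm$ close to $q$, on either side in that direction. For $z$ near $q$ the broken line $q_-zq_+$ is monotone. Apply Lemma 3 to a basis adapted to $\Lambda_{q_-}$ and $\Lambda_{q_+}$. ∎

**Lemma 5.** Let $p$ be any point. For every $q\ne p$ close to $p$, the point $p$ together with some neighbourhood of $q$ is flat. The same holds if the domain is an upper half-disc centred at $p$, the $w_i$ extend holomorphically across $p$, and $\Lambda_z$ extends continuously to $p$.

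*Proof.* **Step 1: $q$ is joined to $p$ by a path that is monotone away from $p$.** Choose a ramified coordinate $\zeta=\rho e^{i\theta}$ at $p$ in which the $w_i$ are holomorphic. In the half-disc case take $\zeta=z-p$. Consider the nonconstant functions among the $\phi_i-\phi_j$, normalized to vanish at $p$, together with $\operatorname{Im}\zeta$.

Each of them is $\rho^k$, with $k\ge1$, times an analytic function of $(\rho,\theta)$ whose zeros on $\rho=0$ are simple. So on a compact range of $\theta$ it has the form
$$f=\rho^k\cdot(\text{unit})\cdot\prod_u(\theta-\theta_u(\rho))$$
with $\theta_u$ analytic. For small $\rho>0$, the distinct curves $\theta_u$ coming from all these functions are disjoint.

The closed region between consecutive curves $\theta_-,\theta_+$ is filled by the paths $\theta=(1-s)\theta_-(\rho)+s\theta_+(\rho)$, for $0\le s\le1$. Along such a path, $|\theta-\theta_u|$ is a fixed convex combination of $|\theta_--\theta_u|$ and $|\theta_+-\theta_u|$. Each of these two analytic functions is zero or has logarithmic derivative bounded below. So along the path either $f\equiv0$, or
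$$\tfrac{d}{d\rho}\log|f|\ge k/\rho-O(1)>0$$
for small $\rho$, uniformly in $s$. Including $\operatorname{Im}\zeta$ keeps the paths in the half-disc.

**Step 2.** Normalize $\phi_i(q)=0$. Let $e_i$ be a flat basis near $q$, and let $q'\ne q$ be a nearby point of the path. By Lemma 4, continuity at $p$, and Lemma 3, there is a basis $f_i$ of $\Lambda_q$ that is flat for $\{q,q',p\}$.

Write $e_j=\sum_i g_{ij}f_i$. Then $g\in GL_n(\mathcal O)$ and $v(g_{ij})\le\phi_i(q')-\phi_j(q')$. Define $e_j'$ by deleting the terms with $\phi_i(q')<\phi_j(q')$. Their coefficients lie in $\mathfrak m$, so $e'$ is still a flat basis on a smaller neighbourhood of $q$.

The numbers $\phi_i(p)$ have the same order and the same ties as the $\phi_i(q')$. Hence the vectors $\varpi^{\phi_j(p)}e'_j$ lie in $\Lambda_p$. Comparing determinants, they form a basis of it. ∎

## 3. A flat triangulation of the polygon

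We return to (1). A *limit at* $A\in\mathcal A$ consists of sequences $t_k\to\infty$ and $A^{(k)}\to A$ in $\mathcal A$, together with $\omega$. It gives lattices $\Lambda_z$, equal to a constant $\Lambda_a$ on $I_a$. It also gives a vector $x=\lim_\omega h^{t_k}(A^{(k)})$, finite by Gronwall's inequality.

We use the following theorem of Speyer.

**[Sp, §1].** There are constants $c_\pm$, depending only on $n$, with these properties. If $H_1,H_2,H_3$ are positive definite, then the logarithms of the coefficients of $\det(y_1H_1+y_2H_2+y_3H_3)$ satisfy the hive inequalities up to an error $c_-$. Conversely, an array satisfying them with margin $c_+$ arises in this way.

So $x$ is a hive. Near $z_a$ there is no resonance, so $\Psi=C(z-z_a)^{itA_a/2\pi}(1+O(z-z_a))$ for a constant matrix $C$. Hence
$$H_a=CC^*,\qquad H_{a-1}=Ce^{-tA_a}C^*. \tag{2}$$
Thus the boundary of $x$ is the list of spectra of $A$.

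By Rellich's theorem, the forms $w_i\,dz$ are single-valued near each point of $\mathbb R\cup\infty$. They are holomorphic except for simple poles at the $z_a$, whose residues are the eigenvalues of $A_a$. So $S$ is unramified over the real axis, and the $\phi_i$ are constant along each $I_a$.

**Lemma 6.** The lattices $\Lambda_z$ stay bounded near $z_a$. For $q$ in the open half-plane near $z_a$, the lattices $\Lambda_{a-1},\Lambda_a$ together with a neighbourhood of $q$ are flat.

*Proof.* Move $z_a$ to $0$ and write $zL^{(k)}(z)=D+E(z)$ with $D=A_a$. For large $k$, $E$ is small in the algebra of absolutely convergent power series on a small fixed disc. Use the blocks given by the eigenspaces of $D$. We seek $G=1+R$, with $R$ off-diagonal, such that
$$[D,R]+\tfrac{2\pi}{it}zR'=(GE)_{\rm off}-(GE)_{\rm diag}R.$$
On the coefficient of $z^j$ in the block of eigenvalues $\mu\neq\mu'$, the left side acts by $\mu-\mu'-2\pi ij/t$. This has modulus at least $|\mu-\mu'|$. So the contraction principle gives a solution that is small uniformly in $k$.

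Now $\Psi G^{-1}$ defines the same lattices as $\Psi$. It solves the block-diagonal system with coefficient $(D+(GE)_{\rm diag})/z$. Hence $\Lambda_z=\bigoplus_\mu\Lambda_z^\mu$ for a fixed decomposition of $\mathbb K^n$.

Multiply the solution of the $\mu$-block by $z^{-it\mu/2\pi}$. Since $E(0)\to0$, its limiting coefficient is then holomorphic at $0$. So $\varpi^{\mu\arg(z)/\pi}\Lambda^\mu_z$ is Lipschitz on the punctured closed half-disc. It is constant on each real radius, so the two constants agree and it extends continuously to $0$. Apply Lemma 5 to each block. ∎

Replace each pole by its half-circle of directions, and collapse each $I_a$ to a point. The half-plane becomes our polygon. Make the same modification to $S$.

**Proposition 7.** For each limit at $A$, the polygon has a triangulation with these properties.

- Its boundary vertices are $0,\dots,m-1$.
- Its interior vertices are the special points of the open half-plane and some points of $\mathbb Q(i)$.
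- The vertices of each triangle are flat, the $\phi_i$ being primitives of $d\phi$ on the $n$ lifts of the triangle to $S$, counted with multiplicity.

*Proof.* Cover $\mathbb R\cup\infty$ by finitely many of the half-discs from Lemmas 5 and 6. Take a large rectangle in the open half-plane, with rational corners, whose boundary lies in their union and surrounds all interior special points. On its bottom side choose rational points $q_a$ near $z_a$.

Use the triangles $(a-1,a,q_a)$, and cone the arc of the rectangle from $q_a$ to $q_{a+1}$ to the vertex $a$. Surround each interior special point by a small rational square, and cone its boundary to that point. Triangulate the remaining compact region with rational vertices. By Lemmas 4–6 and compactness, all triangles are flat once this last triangulation is fine enough. ∎

**Lemma 8.** Consider two limits, at $A$ and $A'$. Move their lattices to a common valued field by isometric embeddings and linear isomorphisms. If $\Lambda_a=\Lambda'_a$ for all $a$, then $\Lambda_z=\Lambda'_z$ for all $z$, and $\chi(A)=\chi(A')$.

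*Proof.* Let $\psi(z)=\inf\{s:\Lambda_z\subset\varpi^s\Lambda'_z\}$. Away from finitely many points, $\psi$ is locally $\max_{i,j}(v(g_{ij})+\phi_j-\phi'_i)$ for a constant matrix $g$. So it is subharmonic. It is bounded and tends to $0$ along the $I_a$. By the maximum principle with finitely many exceptional points, $\psi\le0$. By symmetry, $\Lambda_z=\Lambda_z'$.

Comparing $\vec d$ at nearby points shows that the multisets $\{d\phi_i\}$ and $\{d\phi'_i\}$ agree on every tangent vector. Hence $\{w_i\}=\{w_i'\}$. ∎

## 4. The cocycle

A *decorated flag* is a basis $f_1,\dots,f_n$, up to adding multiples of earlier vectors to later ones. Given decorated flags $f^a$, let $X_{\mathbf p}$ be the determinant formed from the first $\mathbf p_a$ vectors of each $f^a$. The flags are *in general position* if these determinants are nonzero.

Over a valued field $E$, let $\mathsf G=(E^*/(1+\mathfrak m))\otimes\mathbb Q$, with the induced map $v:\mathsf G\to\mathbb R$. Put $\mathsf W=\bigwedge^2\mathsf G/\bigwedge^2\ker v$. We use two kinds of maps out of $\mathsf W$:

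- the map $\bigwedge^2v$, with values in $\bigwedge^2_{\mathbb Q}\mathbb R$;
- for a $\mathbb Q$-linear $\ell:\mathbb R\to\mathbb Q$, contraction with $\ell\circ v$, with values in $\mathsf G$.

Write $[\alpha,\beta,\gamma]=\alpha\wedge\beta+\beta\wedge\gamma+\gamma\wedge\alpha$. This depends only on the differences of the arguments. For three flags in general position, define an element of $\mathsf W$ by
$$W(a,b,c)=\sum_{|\mathbf q|=n-1}[X_{\mathbf q+\mathbf a},X_{\mathbf q+\mathbf b},X_{\mathbf q+\mathbf c}]-\sum_{|\mathbf q|=n-2}[X_{\mathbf q+\mathbf b+\mathbf c},X_{\mathbf q+\mathbf c+\mathbf a},X_{\mathbf q+\mathbf a+\mathbf b}].$$
The sums run over the upward and downward unit triangles of the triangle $abc$ of size $n$. The expression is alternating in $a,b,c$ and $GL_n$-invariant. It is a specialization of the $K_2$ class of Fock and Goncharov [FG].

**Lemma 9.** For four flags in general position, the alternating sum of $W$ over the four triples is zero.

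*Proof.* Cut the tetrahedron of size $n$ into unit tetrahedra, inverted unit tetrahedra and octahedra. Their faces are, respectively, all upward, all downward, and four of each kind. The bracket is a coboundary, so it sums to zero over the boundary of each cell.

Give downward faces a minus sign and sum over all cells. Interior faces cancel, leaving the required alternating sum. Tetrahedra contribute zero. An octahedron contributes twice the sum over its upward faces, which is
$$\pm2\,[X_{ab}X_{cd},\,X_{ac}X_{bd},\,X_{ad}X_{bc}],\qquad X_{ab}:=X_{\mathbf q+\mathbf a+\mathbf b}.$$
By the Plücker relation, a signed sum of these three products vanishes. So either they have the same valuation, or two of them have the same class in $\mathsf G$. In both cases the bracket is zero in $\mathsf W$. ∎

We attach *generic flags* to finitely many lattices as follows. Choose a basis of each lattice and multiply it by its own matrix of indeterminates. Let $\mathbb K'$ be the resulting rational function field, where the valuation of a polynomial is the largest valuation of its coefficients. The new bases span the extended lattices and are in general position. Moreover,
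$$v(X_{\mathbf p})=\max\{v(\det):\ \mathbf p_a\text{ columns taken from }\Lambda_a\text{ for each }a\}. \tag{3}$$
This is the passage from lattices to hives studied by Kamnitzer [Ka].

For a limit at $A$, use the bases $\Psi(s_a)$ with fixed $s_a\in I_a$ and $s_0=\infty$. The Cauchy–Binet formula then gives $v(X_{\mathbf p})=x_{\mathbf p}$.

**Lemma 10.** For the generic flags of a flat triple,
$$\textstyle\bigwedge^2v\,(W(a,b,c))=\sum_i[\phi_i(a),\phi_i(b),\phi_i(c)].$$
The differences of the $v(X_{\mathbf p})$ are sums of increments of the $\phi_i$ between the three points.

*Proof.* By (3), up to a common constant, the $v(X_{\mathbf p})$ are the coefficients of the tropical product of the $n$ linear forms with coefficients $(\phi_i(a),\phi_i(b),\phi_i(c))$. This gives the last claim.

For generic coefficients, the subdivision dual to these $n$ tropical lines has one upward unit triangle for each line and one unit rhombus for each crossing. The triangles give the stated terms. On a rhombus the values are affine, so its two halves cancel. These descriptions of the values on unit triangles are linear identities, and there are finitely many subdivisions. So they persist in the limit to nongeneric coefficients. ∎

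Let $W_{\mathcal T}$ be the sum of $W$ over the positively oriented triangles of $\mathcal T$. Regard it for the moment as a formal expression in symbols $X_{\mathbf p}$. Its contraction with $u\in\mathbb Q^\Delta$ has the form $2\sum c_{\mathbf p}(u)X_{\mathbf p}$.

**Lemma 11.** Suppose $u$ vanishes on the sides of the polygon, and $c_{\mathbf p}(u)=0$ for all $\mathbf p$ other than corners. Then $u=0$.

*Proof.* For $\mathbf p$ interior to a triangle, $c_{\mathbf p}$ is the alternating sum of $u$ over its six neighbours. For $\mathbf p$ interior to a side of the polygon, it is the difference of $u$ at the two neighbours off that side.

Take a triangle with two sides on the boundary, and consider its rows parallel to one of these sides. If $u$ vanishes on rows $0,\dots,k$, the equations in row $k$ make $u$ constant on row $k+1$. That row meets the other boundary side, so the constant is zero. Remove the triangle and use induction. ∎

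Let $\Gamma(A)\subset\mathbb R$ be the group of periods. Let $\Gamma^+(A)$ be the $\mathbb Q$-span of the integrals of $d\phi$ along paths in $S$ whose endpoints lie over the $I_a$, the interior special points, or $\mathbb Q(i)$. Both are countable and contain the eigenvalues of the $A_a$.

Suppose the $A_a$ have simple spectra. Then the spectral curve is reduced, and $S$ has a set $\mathsf V$ of $mn$ points over the corners. The discriminant of $\chi(A)$ has at most $n(n-1)(m-2)/2$ zeros in the upper half-plane. So Riemann–Hurwitz gives
$$\operatorname{rank}H_1(S,\mathsf V)\le mn-n+n(n-1)(m-2)/2=N. \tag{4}$$

We make three definitions.

- A tuple $A$ is *generic* if its spectra are simple and $\Gamma(A)$ has rank $N$.
- A hive $x$ is *irrational* if the $\mathbb Q$-span $\mathbb Qx$ of its coordinates has dimension $N$.
- A limit is *Gauss* if, for every nonzero $P\in\mathbb Q[X_{\mathbf p}:\mathbf p\in\Delta]$, the valuation $v(P)$ is the largest valuation of a monomial of $P$.

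A limit with irrational hive is Gauss. Indeed, distinct monomials in the $X_{\mathbf p}$, $\mathbf p\ne\mathbf o$, have distinct valuations. Also $X_{\mathbf o}$ is a determinant of indeterminates, so every nonzero rational polynomial in it has valuation $0$.

**Proposition 12.** Consider a limit at $A$ with hive $x$.

(i) If the limit is Gauss, all coordinates of $x$ lie in $\Gamma^+(A)$.

(ii) $A$ is generic if and only if $x$ is irrational. In that case $\mathbb Qx=\mathbb Q\Gamma(A)$.

*Proof.* Attach generic flags to all vertices of the triangulation in Proposition 7. That triangulation has the same boundary as $\mathcal T$, so Lemma 9 gives
$$W_{\mathcal T}=\sum_{\text{flat triangles}}W. \tag{5}$$

(i) Let $\ell$ vanish on $\Gamma^+(A)$ and put $u=\ell(x)$. Then $u$ vanishes on the sides. By Lemma 10, contraction with $\ell\circ v$ kills the right side of (5). So $\sum c_{\mathbf p}(u)X_{\mathbf p}=0$ in $\mathsf G$.

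The Gauss property says that no nontrivial Laurent monomial lies in $1+\mathfrak m$. Hence the $X_{\mathbf p}$ are independent in $\mathsf G$. By Lemma 11, $u=0$. As $\ell$ was arbitrary, (i) follows.

(ii) Under either hypothesis the spectra are simple. Let $\ell$ vanish on the eigenvalues, and put $u=\ell(x)$. Let $\delta$ be the real 1-cocycle on the lifted triangulation of $S$ obtained by integrating $d\phi$. Its values on boundary edges are eigenvalues, so $\ell\delta$ defines a class in $H^1(S,\partial S;\mathbb Q)$. Let $\gamma_\ell\in H_1(S;\mathbb Q)$ be the Lefschetz dual class.

Apply $\bigwedge^2v$ to (5) and contract with $\ell$. By Lemma 10, the right side becomes $\ell\delta\cup\delta-\delta\cup\ell\delta$ evaluated on $S$. Therefore
$$\sum_{\mathbf p}c_{\mathbf p}(u)\,x_{\mathbf p}=\int_{\gamma_\ell}d\phi. \tag{6}$$

Suppose $A$ is generic and $\ell$ kills $\mathbb Qx$. By (4), integration is injective on $H_1(S,\mathsf V;\mathbb Q)\supset H_1(S;\mathbb Q)$. So (6) gives $\gamma_\ell=0$, and $\ell$ kills all periods. Hence $\Gamma(A)\subset\mathbb Qx$.

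Suppose $x$ is irrational and $\ell$ kills $\Gamma(A)$. Then $\gamma_\ell=0$, so (6) and Lemma 11 give $u=0$. Hence $\mathbb Qx\subset\mathbb Q\Gamma(A)$.

Both spaces have dimension at most $N$, so in each case they are equal. ∎

## 5. Convergence and continuity

### Almost every tuple is generic

We use a theorem of Beauville [Be]. When the spectral curve is smooth, the complex matrix polynomials with that curve form a principal $PGL_n$-bundle over the complement of a theta divisor in its Jacobian. In particular, $\chi:\mathcal A_{\mathbb C}\to B_{\mathbb C}$ is dominant, with irreducible general fibre. So at almost every $A\in\mathcal A$ the curve is smooth, the spectra are simple, and $\chi$ is a submersion.

A nonzero real variation of such a curve changes $w\,dz$ by a nonzero differential $\eta$. It is real along $\partial S$, and holomorphic except for simple poles over the $z_a$. Suppose all periods are stationary. Then the residues of $\eta$ vanish, and $\operatorname{Im}\int\eta$ is a single-valued harmonic function vanishing on $\partial S$. This forces $\eta=0$, a contradiction.

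By (4), a basis of periods therefore gives local coordinates on $B$. Their values are rationally independent almost everywhere.

### Convergence

Let $A$ be generic. The set
$$\bigcap_{T\ge1}\overline{\{h^t(A'):t\ge T,\ |A'-A|\le1/T\}}$$
is a decreasing intersection of compact connected sets, so it is connected. By Proposition 12(ii) it is countable. Hence it is a single irrational hive $h(A)$, and
$$h^t(A')\to h(A)\quad\text{as }(t,A')\to(\infty,A). \tag{7}$$
In particular, $h$ is continuous on the set of generic tuples.

**Lemma 13.** Suppose generic $A^{(k)}$ converge to $A$ and $h(A^{(k)})\to x$. Then $x$ is the hive of a Gauss limit at $A$.

*Proof.* Enumerate the nonzero rational polynomials $P_1,P_2,\dots$ in the $X_{\mathbf p}$. For given $t$ and $A^{(k)}$, $P_j(X)$ is a complex polynomial in the indeterminates. Let $\|P_j\|$ be the largest modulus of its coefficients.

Every limit at $A^{(k)}$ is Gauss. So, as $t\to\infty$, $\frac2t\log\|P_j\|$ tends to the tropicalization of $P_j$ evaluated at $h(A^{(k)})$. Choose $t_k\ge k$ so that the errors for $j\le k$, and the error in (7), are below $1/k$. ∎

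### Continuity

For $A\in\mathcal A$, the solution of (1) in the lower half-plane is $(\Psi(\bar z)^*)^{-1}$. So $H_a$ is the monodromy along a loop around $z_1,\dots,z_a$. Thus $F_{\mathbf p}$ extends to an entire function on $\mathcal A_{\mathbb C}$.

The functions $\frac1t\log|F_{\mathbf p}|$, $t\in\mathbb N$, are plurisubharmonic and locally uniformly bounded above. Let $U$ be the upper semicontinuous regularization of their $\limsup$. It is plurisubharmonic, and equals the $\limsup$ outside a pluripolar set [BT]. Pluripolar sets meet the real form $\mathcal A$ in null sets. Hence $U=h_{\mathbf p}$ almost everywhere on $\mathcal A$.

*Claim: the essential range of $U$ on any open cube in $\mathcal A$ is an interval.* Suppose it avoids $[\alpha,\beta]$, with $\alpha<\beta$. Then $\tilde U=\max(U,\alpha)-\max(U,\beta)$ takes at most two values almost everywhere on the cube.

On each complex line, $\tilde U$ is a difference of locally bounded subharmonic functions. Such functions lie in $W^{1,2}_{\rm loc}$, and their mollifications converge pointwise. So the restriction of $\tilde U$ to a real line is its Sobolev trace, and lies in $H^{1/2}_{\rm loc}$. An $H^{1/2}$ function on an interval has connected essential range [BN].

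Hence $\tilde U$ is essentially constant on almost every coordinate segment of the cube, and so on the cube. This proves the claim.

Now let $A\in\mathcal A$ be arbitrary. By (7), the essential range on a cube is the closure of the set of values of $h_{\mathbf p}$ at its generic points. Shrinking the cube to $A$, the cluster values of $h_{\mathbf p}$ at $A$ form an interval. By Lemma 13 and Proposition 12(i), they lie in the countable set $\Gamma^+(A)$. So there is only one cluster value.

Thus $h$ extends continuously to $\mathcal A$, which proves **Theorem 1(a)**. By Lemma 13, every $A$ has a Gauss limit with hive $h(A)$.

### Flips

A flip is a sequence of steps, each exchanging one determinant for another through a three-term Plücker relation [FG]. Start from an irrational hive. The two known products in the relation have different valuations, so
$$x_{bd}=\max(x_{ab}+x_{cd},\,x_{ad}+x_{bc})-x_{ac}.$$
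The new coordinates are again rationally independent, so the argument repeats. This proves **Theorem 1(e)** for generic $A$, and for all $A$ by continuity.

*Remark.* "Almost everywhere" cannot be dropped from (a). Take $A=(D,-D,D,-D)$ with $D=\operatorname{diag}(1,-1)$. The pointwise limits at the midpoints of both diagonals are $0$, whereas by (e) the corresponding values of $h$ add up to $2$.

## 6. The homeomorphism

### The map $h$ factors through $\chi$

The upper bound in the proof of Lemma 4 shows that $U(A)$ is at most a locally bounded function of $\chi(A)$, for all $A\in\mathcal A_{\mathbb C}$. A plurisubharmonic function that is bounded above on an irreducible affine variety is constant. So $U=f\circ\chi$ over a Zariski open subset of $B_{\mathbb C}$, with $f$ plurisubharmonic.

Being locally bounded above, $f$ extends plurisubharmonically to $B_{\mathbb C}$. The plurisubharmonic functions $U$ and $f\circ\chi$ agree almost everywhere, hence everywhere.

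It remains to check that $U(A)=h_{\mathbf p}(A)$ for every $A\in\mathcal A$. Upper semicontinuity gives $\ge$. For the converse, choose a real line through $A$ on which $U=h_{\mathbf p}$ almost everywhere. On each of the two half-discs about $A$ in its complexification, $U$ is at most the harmonic extension of its boundary values. Since $h_{\mathbf p}$ is continuous, $\limsup U\le h_{\mathbf p}(A)$ at $A$ from both half-discs. The submean inequality gives $\le$.

### Injectivity

By [FG, §9], the $X_{\mathbf p}$, $\mathbf p\in\Delta$, are birational coordinates on $m$-tuples of decorated flags modulo $SL_n$. That reference uses bases of determinant one; our corner coordinates record the rescaling of the last vectors.

In a Gauss limit the $X_{\mathbf p}$ are algebraically independent. Put two of the flags in normal form by an element of $SL_n$. The configuration then becomes one universal configuration over $K=\mathbb Q(X_{\mathbf p}:\mathbf p\in\Delta)$.

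This configuration determines the lattices $\Lambda_a$. Indeed, let
$$e_i=f_i^a+\sum_{j<i}c_{ij}f^a_j$$
be the unique vector of this form in the span of $f^{a+1}_1,\dots,f^{a+1}_{n-i+1}$. By Cramer's rule and the maximality in (3), $c_{ij}\in\mathcal O$. So the $e_i$ form a basis of $\Lambda_a$. They depend only on the decorated flags, and in the normal form they lie in $K^n$.

Now suppose $h(A)=h(A')$, and take Gauss limits at $A$ and $A'$ with this hive. They induce the same valuation on $K$. Two valued extensions of $K$ embed in a common one, and there the boundary lattices coincide. By Lemma 8, $\chi(A)=\chi(A')$.

### Surjectivity

Let $x$ be an irrational hive in the interior of the cone. For large $t$, Speyer's theorem realizes $e^{tx}$ on each triangle by positive definite matrices. Two pairs with the same polynomial $\det(yH+y'H')$ are congruent by a matrix with $|\det|=1$. So we can glue along the diagonals, obtaining $H_0=1,H_1,\dots,H_{m-1}$ with $F_{\mathbf p}=e^{tx_{\mathbf p}}$ for $\mathbf p\in\Delta$.

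By the Wiener–Masani theorem [WM], a bounded, uniformly positive matrix function on $\mathbb R$ equals $\Psi\Psi^*$ almost everywhere, with $\Psi^{\pm1}$ bounded and holomorphic on the upper half-plane. Apply this to the function equal to $H_a$ on $I_a$.

The formula $\Psi(z)=H_a(\Psi(\bar z)^*)^{-1}$ continues $\Psi$ across $I_a$, keeping $\Psi^{\pm1}$ bounded. So $\Psi^{-1}d\Psi$ extends to the sphere minus the $z_a$, and is anti-Hermitian on the real axis. By Cauchy's estimate, it has at most simple poles. After a unitary normalization, $\Psi$ therefore solves (1) for some $A^t\in\mathcal A$, and $h^t(A^t)=x$.

By (2), the $A^t$ are bounded. Let $A$ be a cluster point. By Proposition 12(ii), $A$ is generic, and by (7), $h(A)=x$. So $h$ has dense image.

The map $h$ is proper, because it determines the spectra, and so is $\chi$. Hence $\bar h$ is a proper continuous bijection onto the hive cone. This proves **Theorem 1(b)**.

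## 7. Integrality

Let $\mathbb Zx$ be the group generated by the coordinates of $x$.

**Proposition 14.** For every $A\in\mathcal A$, we have $\Gamma(A)\subset\mathbb Zh(A)$.

*Proof.* Take a Gauss limit at $A$ with hive $x=h(A)$. By §6, we may assume that each $\Lambda_a$ has a basis in $K^n$.

Split the group of Laurent monomials in the $X_{\mathbf p}$ as the kernel of $v$ times a complement isomorphic to $\mathbb Zx$. The kernel generates a trivially valued field. Enlarge it to a subfield $\kappa$ of the algebraic closure $\overline{\mathbb K'}$ that maps isomorphically onto the residue field. By divisibility, extend the complement to a homomorphic section of $v$, again written $s\mapsto\varpi^s$.

In residue characteristic zero, maximal immediate extensions are unique [Kp]. So $\overline{\mathbb K'}$ embeds, compatibly with these choices, in the field of Hahn series $\sum c_s\varpi^s$ over $\kappa$.

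Let $\xi$ be a homomorphism from $\mathbb R/\mathbb Zx$ to the roots of unity. It acts isometrically by
$$\sum c_s\varpi^s\mapsto\sum c_s\,\xi(s)\,\varpi^s.$$
This action fixes $K$, so it preserves each $\Lambda_a$. By Lemma 8 it preserves every $\Lambda_z$. Hence it acts $\kappa$-linearly on $\Lambda_z/\mathfrak m\Lambda_z$.

Suppose a matrix $(g_{ij}\varpi^{\phi_j(z)-\phi_i(z)})$ has entries in $\mathcal O$ for $z$ in an open set. Then its entries with $w_i\ne w_j$ lie in $\mathfrak m$, since a nonconstant harmonic function has no local maximum. Apply this to a change of flat bases near an ordinary point $z$. It shows that the decomposition of $\Lambda_z/\mathfrak m\Lambda_z$ according to the points $\sigma\in S$ over $z$ is independent of the flat basis. In particular, it is $\xi$-stable.

Let $T(\sigma)$ be the trace of $\xi$ on the summand of $\sigma$. If $\xi e_j=\sum_i g_{ij}e_i$ in a flat basis, then
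$$T(\sigma)=\sum_{j\text{ belonging to }\sigma}\bar g_{jj}\,\xi(\phi_j(z)),$$
where the bar denotes reduction mod $\mathfrak m$. So along any path over ordinary points, $T$ is multiplied by $\xi(\int d\phi)$.

Near $I_a$, Lemma 5 gives a flat basis that is also valid for $\Lambda_a$. Since $\xi$ acts trivially on $\Lambda_a/\mathfrak m\Lambda_a$, we have there
$$T(\sigma)=\operatorname{mult}(\sigma)\cdot\xi\Big(\int_{\partial S}^\sigma d\phi\Big),$$
with the integral taken along a short path. Comparing the two ends of a path from $\partial S$ to $\partial S$ shows that $\xi$ is trivial on its period. Such periods generate $\Gamma(A)$, because every component of $S$ has boundary. Finally, the characters $\xi$ separate the points of $\mathbb R/\mathbb Zx$. ∎

## 8. Action variables

Fix $\lambda$ with $M_\lambda\ne\emptyset$, and let $r=\dim P_\lambda$. We use the known equality of total volumes: the principal stratum of $M_\lambda$ has dimension $2r$, and
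$$\operatorname{Vol}(M_\lambda)=(2\pi)^r\operatorname{vol}(P_\lambda). \tag{8}$$

For rational $\lambda$, $M_\lambda$ is a projective GIT quotient [Sj]. By [KT1], its Hilbert function counts the lattice points of $kP_\lambda$ for sufficiently divisible $k$. Leading coefficients give (8).

For real $\lambda$, vary $\lambda$ slightly within the smallest rational subspace containing it. The flag types, the Hilbert–Mumford conditions and the combinatorial type of $P_\lambda$ depend on the signs of finitely many rational linear forms, so they do not change. The quotient variety is therefore fixed. Its reduced Kähler form has continuous local potentials [HHL], and its class is linear in $\lambda$. Both sides of (8) are then polynomials that agree at rational points.

### The flows

Let $\mathcal F(s,w)$ be a real polynomial in $w$ with coefficients in $C_c^\infty(\mathbb R\setminus\{z_1,\dots,z_m\})$. Put
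$$\mathcal H=\int\operatorname{tr}\mathcal F(s,L(s))\,ds,\qquad R(s)=\partial_w\mathcal F(s,L(s)),\qquad Q(z)=i\int\frac{R(s)\,ds}{s-z}.$$
Functions of the form $\mathcal H$ include a coordinate system on $B$.

We have $Q(z_a)=i\nabla_a\mathcal H$ and $[R(s),L(s)]=0$. So Hamilton's equations read $\dot L=[Q,L]$. The flow is isospectral, which is the usual proof that the components of $\chi$ commute.

Write $L_\tau=G_\tau L_0G_\tau^{-1}$, where $\dot G=QG$ and $G_0=1$. Then $G_\tau$ is holomorphic and invertible on the upper half-plane, and smooth up to the boundary. On the real axis $Q+Q^*=-2\pi R_\tau$, and $R_\tau=G_\tau R_0G_\tau^{-1}$. Hence
$$G_\tau^*G_\tau=e^{-2\pi\tau R_0}. \tag{9}$$

The set $B_\lambda=\chi(M_\lambda)$ is semialgebraic. By Theorem 1(a) and (b), it is homeomorphic to $P_\lambda$, so it has dimension $r$. The lower strata of $M_\lambda$ have images of dimension less than $r$, because the components of $\chi$ commute.

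Remove from $B_\lambda$ a closed semialgebraic set of dimension less than $r$. We obtain a manifold $B^\circ$ over which $\chi$ is a proper submersion from the principal stratum, and over which the reduced spectral curves normalize simultaneously. By the Liouville–Arnold theorem, the fibres over $B^\circ$ are finite unions of tori. Each component over a small open set $V$ has real analytic action coordinates $J_1,\dots,J_r$.

**Lemma 15.** Each $J_j$ is a period plus a constant.

*Proof.* Fix $b\in V$, and choose $\mathcal H$ with $d\mathcal H=dJ_j$ at $b$. On the torus over $b$, $L_{2\pi}$ is then unitarily conjugate to $L_0$. Multiplying $G_{2\pi}$ by a constant unitary matrix gives a matrix function $G$ that commutes with $L_0$.

For $\sigma\in S$ over an ordinary point, let $f(\sigma)$ be the determinant of $G$ on the corresponding generalized eigenspace. Both $f$ and $1/f$ are bounded, so $f$ extends to a nowhere vanishing holomorphic function on $S$. By (9),
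$$\log|f|=-2\pi^2\operatorname{mult}(\sigma)\,\partial_w\mathcal F\quad\text{on }\partial S.$$

Take a tangent vector to $V$ at $b$, and let $\eta$ be the variation of $w\,dz$ at fixed $z$. In a local coordinate on the simultaneous normalization, $\eta=\delta w\,dz-\delta z\,dw$. The residues are fixed, so $\eta$ is holomorphic on all of $S$. It is real along $\partial S$. Stokes' theorem and $d\log f\wedge\eta=0$ give
$$\delta\mathcal H=-\frac1{2\pi^2}\int_{\partial S}\log|f|\;\eta=-\frac1{2\pi^2}\int_Sd\arg f\wedge\operatorname{Im}\eta=-\frac1\pi\int_\gamma\operatorname{Im}\eta.$$
Here $\gamma\in H_1(S,\partial S;\mathbb Z)$ is dual to the integral class $d\arg f/2\pi$.

So at each $b$, $dJ_j$ is the differential of a period. There are countably many $\gamma$, so by analyticity one of them works throughout $V$. ∎

### Proof of Theorem 1(c) and (d)

First, $\bar h(B_\lambda\setminus B^\circ)$ is null in $P_\lambda$. To see this, divide $B_\lambda\setminus B^\circ$ into equisingular strata. On each stratum, the elements of $\Gamma^+$ are the values of countably many locally defined analytic functions. By Proposition 12(i), the image is covered by countably many analytic images of manifolds of dimension less than $r$.

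Now take $V$ and $J=(J_1,\dots,J_r)$ as above, with the $J_j$ normalized to be periods. By Proposition 14, $\bar h(V)$ is the union of the relatively closed sets
$$C_Z=\{x\in\bar h(V):J(\bar h^{-1}x)=Zx\},$$
where $Z$ runs over integer matrices. In lattice coordinates on $P_\lambda$, the linear part of $Z$ is an integer $r\times r$ matrix. If $C_Z$ has positive measure, this matrix is nonsingular, since $J\circ\bar h^{-1}$ is injective. Its determinant then has modulus at least $1$.

Therefore, for every Borel set $E\subset V$, each component of $\chi^{-1}(V)$ contributes
$$(2\pi)^r\operatorname{vol}J(E)\ \ge\ (2\pi)^r\operatorname{vol}\bar h(E)$$
to the Liouville measure of $\chi^{-1}(E)$. Sum over a partition of $B^\circ$ and compare with (8). We conclude that:

- equality holds for every $E$;
- the complement of $\chi^{-1}(B^\circ)$ is null;
- the fibres over $B^\circ$ are connected;
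- the determinant is $\pm1$ whenever $C_Z$ has positive measure.

The first two statements prove (c).

By Baire's theorem, the interiors of the $C_Z$, for all $V$, form a dense open subset of $P_\lambda$. Its preimage is dense, because $\chi^{-1}(B^\circ)$ is dense and $\chi$ is open there. Over this subset, $h$ differs locally from the action coordinates by a translation and an element of $GL_r(\mathbb Z)$. This proves (d) and completes the proof of Theorem 1. ∎

## 9. Proof of Theorem 2

We use two results of Simpson [Si1, Si2]. The variety $\mathcal M_B$ is irreducible of dimension $2n^2(g-1)+2=2g_\Sigma$. The map $\hbar:\mathcal M_{\rm Hod}\to\mathbb C$ is smooth at stable points.

The Higgs bundles with spectral curve $\Sigma$ are stable and form a compact connected torus. A holomorphic differential with zero real periods vanishes, so the real periods are local coordinates on the Hitchin base. This gives the assertion about almost every curve.

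Take a convergent sequence as in the theorem, and put $t_k=1/\hbar_k$. In local smooth frames, the flat connections are $d+t_k(\Phi+o(1))$. So §2 applies on the universal cover of $C$, with $d\phi=2\operatorname{Re}\vartheta$. It gives a representation $\rho:\pi_1(C)\to GL_n(\mathbb K)$ and equivariant lattices. By Lemmas 4 and 5, $C$ has a triangulation with flat triangles, having the branch points among its vertices.

Choose decorated flags equivariantly at the vertices, in general position on each triangle, and put
$$\tau(\rho)=\sum_{\text{triangles of }C}\textstyle\bigwedge^2v\,(W)\ \in\ \bigwedge^2_{\mathbb Q}\mathbb R.$$
This does not depend on the flags. Indeed, replace them by indeterminate flags one vertex at a time, and apply Lemma 9 around that vertex.

Computing with the generic flags of the lattices, Lemma 10 gives
$$\tau(\rho)=2\sum_{j=1}^{g_\Sigma}\Big(\int_{\alpha_j}d\phi\Big)\wedge\Big(\int_{\beta_j}d\phi\Big), \tag{10}$$
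where $\alpha_j,\beta_j$ is a symplectic basis of $H_1(\Sigma,\mathbb Z)$. Up to normalization, this is the Sah–Arnoux–Fathi invariant of $d\phi$.

Let $K\subset\mathbb K$ be the field generated over $\mathbb C$ by the values at $\rho$ of the regular functions on $\mathcal M_B$. Conjugates of $\rho$ converge, in the valuation topology, to its semisimplification $\rho^{ss}$. Since $\tau$ is computed from the valuations of finitely many nonzero determinants, $\tau(\rho)=\tau(\rho^{ss})$.

We can conjugate $\rho^{ss}$ into $GL_n(\overline K)$ and choose the flags over $\overline K$. Hence $\tau(\rho)\in\bigwedge^2(\mathbb Q\,v(K^*))$. The $2g_\Sigma$ periods in (10) are rationally independent, so contracting (10) shows that they all lie in $\mathbb Q\,v(K^*)$. Elements with rationally independent valuations are algebraically independent over $\mathbb C$. Therefore
$$2g_\Sigma\le\dim_{\mathbb Q}\mathbb Q\,v(K^*)\le\operatorname{trdeg}_{\mathbb C}K\le\dim\mathcal M_B=2g_\Sigma.$$
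So $\rho$ maps to the generic point of $\mathcal M_B$. Thus $F(\rho)\ne0$, and $v(F(\rho))$ is a rational combination of periods of $d\phi$.

This holds for every sequence. Hence $\hbar\log|F|$ is finite and bounded near the torus, for $\hbar>0$. Its cluster values there lie in the countable set of numbers $\operatorname{Re}\int_\gamma\vartheta$ with $\gamma\in H_1(\Sigma,\mathbb Q)$. By smoothness of $\hbar$, the torus has a basis of neighbourhoods whose parts over $\hbar>0$ are connected. So the cluster set is connected, and is a single point. ∎
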